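\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\def\co{\colon\thinspace}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Hg}{\mathcal{H}_g}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\db}{\bar{\partial}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Dirac braid relators and the Siebert--Tian conjecture]
{Positive counts of Dirac braid relators and the Siebert--Tian conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

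\begin{abstract}
We prove the conjecture of Siebert and Tian that every hyperelliptic Lefschetz fibration
over the $2$--sphere without reducible fibers is holomorphic.
The proof finds a non-negative integer whose parity is Endo and Kamada's count of Dirac braid relators,
and uses its sign to deform the branch curve to an algebraic curve.
As an application, we classify these fibrations in every genus $g\geq 2$ without stabilization.
Each of them is a fiber sum of copies of three classical fibrations.
\end{abstract}

\maketitle

\section{Introduction}

By theorems of Donaldson \cite{Do} and Gompf \cite{GS}, Lefschetz fibrations play the role
for symplectic $4$--manifolds that pencils of curves play for projective surfaces.
A basic problem is to decide which of them come from complex geometry.
Over the $2$--sphere, all fibrations of genus one with singular fibers do
(see Moishezon \cite{Mo}).
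In genus two there are non-holomorphic fibrations with reducible fibers
(see Ozbagci and Stipsicz \cite{OS} and Smith \cite{Sm}).
Siebert and Tian \cite{ST1,ST2} conjectured that
\emph{every hyperelliptic Lefschetz fibration over the $2$--sphere without reducible fibers
is holomorphic}.
Such a fibration of genus $g$ is a double covering of a ruled surface,
branched along a surface of degree $2g+2$ over the base.
In \cite{ST2} they deformed connected symplectic surfaces of degree at most seven over the base
to algebraic curves, and so proved the conjecture for genus two and transitive monodromy.
To our knowledge the conjecture has remained open for every $g\geq 3$.

Much more is known after stabilization by fiber sums.
Auroux \cite{Au} showed that fibrations of genus two become holomorphic in this way,
and Auroux and Smith \cite{AS} pointed out a stabilization theorem for hyperelliptic fibrations
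based on work of Kharlamov and Kulikov \cite{KK}.
Endo and Kamada \cite{EK} obtained a complete stable classification.
Their idea is to count how often one relator of the mapping class group of the marked sphere,
the Dirac braid relator, is needed to trivialize the product of the local monodromies.
For odd $g$ the parity of this count is an invariant $w$,
and it is the only stable invariant besides the numbers of singular fibers.

In this paper we prove the Siebert--Tian conjecture in every genus (Theorem \ref{main}).
We also show that the fibrations in question are classified, with no stabilization,
by the number of singular fibers, the transitivity of the monodromy, and $w$,
and we give a normal form for each class (Theorem \ref{classification}).
Our proof involves an integer count whose parity agrees with the count of Endo and Kamada.
By means of a pseudoholomorphic section we arrange that the Dirac braid relator occurs
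$k\geq 0$ times, and that all occurrences of the other non-Artin relator have the same sign
(Proposition \ref{positive}).
The branch curve is then the graph of a multivalued function which has simple poles and grows
like $z^k$. We prove that such a function can be made algebraic without changing its monodromy
(Proposition \ref{deform}).

The use of fibered almost complex structures, and of a $\db$--equation for the coefficients
of a polynomial defining the curve, is due to Siebert and Tian \cite{ST2}.
What restricts the degree in their work, as in that of Shevchishin \cite{Sh},
is that a limit of curves may have multiple components.
We exclude such limits by fixing one fiber of the curve and minimizing a penalized $L^1$--norm
of the multivalued function.
The inequality $k\geq 0$ gives a bound for the Lagrange multiplier which does not depend on
the curve (Lemma \ref{estimate}).
This bound is a uniform version of the automatic transversality of Gromov \cite{Gr} and of
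Hofer, Lizan, and Sikorav \cite{HLS}.
To make the equation differentiable at singular curves we use a proximal map \cite{Mor}
known from convex clustering \cite{HJBV}.

\section{Hyperelliptic Lefschetz fibrations and braids}

In this section we fix our conventions and recall how the monodromy of a hyperelliptic
Lefschetz fibration is expressed by braids.
Details can be found in \cite{GS}, \cite{ST1}, and \cite[\S 2, \S 3.1]{EK}.

\subsection{Hurwitz systems}

Every Lefschetz fibration in this paper has base $S^2$, genus $g\geq 2$, and $n\geq 1$
singular fibers. Each singular fiber contains one critical point, which is of positive type.
The monodromy is recorded by a \emph{Hurwitz system} $(t_1,\ldots ,t_n)$ of right-handed
Dehn twists with product $1$.
Two $n$--tuples in a group are \emph{equivalent} if they are related by simultaneous
conjugations, by moves $(\ldots ,s,t,\ldots )\mapsto (\ldots ,t,t^{-1}st,\ldots )$,
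and by the inverse moves.
Fibrations with equivalent Hurwitz systems are isomorphic
(Kas \cite{Ka}, Matsumoto \cite{Ma}).

Let $\Hg$ be the centralizer of a hyperelliptic involution $\iota$ in the mapping class group.
It is generated by the Dehn twists $\zeta_1,\ldots ,\zeta_{2g+1}$ along a chain of curves,
and every right-handed non-separating Dehn twist in $\Hg$ is conjugate to $\zeta_1$ in $\Hg$
(see Birman and Hilden \cite{BH} and \cite{ST1}).

\begin{defn}
A Lefschetz fibration is \emph{hyperelliptic} if it is given with a Hurwitz system in $\Hg$.
It is then \emph{transitive} if the entries generate a group which is transitive on the
$2g+2$ fixed points of the involution.
A fibration is \emph{irreducible} if all its vanishing cycles are non-separating.
It is \emph{holomorphic} if it is isomorphic to a holomorphic Lefschetz fibration
of a complex surface over $\PP^1$.
\end{defn}

\subsection{Two relators}\label{relators}

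Let $B_d$ be the Artin braid group, with generators $x_1,\ldots ,x_{d-1}$, and put
\[
\rho_d:=x_1\cdots x_{d-1}x_{d-1}\cdots x_1,\qquad \Delta_d:=(x_1\cdots x_{d-1})^d .
\]
Adding the relator $\rho_d$ to $B_d$ gives the braid group $B_d(S^2)$ of the sphere.
Adding also the \emph{Dirac braid relator} $\Delta_d$ gives the mapping class group
$\mathcal{M}_{0,d}$ of the sphere with $d$ marked points.
The kernel of $B_d(S^2)\to\mathcal{M}_{0,d}$ is $\{1,\Delta_d\}$.
By a \emph{half twist} we mean a conjugate of $x_1$.

We put $N:=2g+2$.
The surjection $B_N\to\Hg$ given by $x_i\mapsto\zeta_i$ induces an isomorphism
$\mathcal{M}_{0,N}\cong\Hg/\langle\iota\rangle$, and it satisfies
\begin{equation}\label{images}
\rho_N\mapsto\iota,\qquad \Delta_N\mapsto 1,\qquad \Delta_{N-1}\mapsto\iota .
\end{equation}
The last formula follows from the others, since $\Delta_{N-1}^{-1}\Delta_N$ is conjugate to
$\rho_N$.

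\begin{lem}\label{lift}
Two systems of conjugates of $\zeta_1$ are equivalent in $\Hg$ if their images are equivalent
in $\mathcal{M}_{0,N}$.
\end{lem}

\begin{proof}
Moves and conjugations lift to $\Hg$, so we may assume that the images are equal.
Corresponding entries then agree up to $\iota$.
They agree exactly, because $\zeta_1$ and $\iota\zeta_1$ act on the first homology of the
fiber with traces $2g$ and $-2g$.
\end{proof}

Let $(t_1,\ldots ,t_n)$ be the Hurwitz system of an irreducible hyperelliptic fibration $f$.
Choose half twists $\alpha_i\in B_N(S^2)$ with the same images in $\mathcal{M}_{0,N}$ as
the $t_i$. Then
\begin{equation}\label{dirac}
\alpha_1\cdots\alpha_n=\Delta_N^{\varepsilon}\quad\text{in } B_N(S^2),\qquad
\varepsilon\in\{0,1\}.
\end{equation}
Thus the Dirac braid relator is used $\varepsilon$ times. For odd $g$ this number is,
by definition, the invariant $w(f)$ of \cite{EK}.

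\begin{thm}[Endo--Kamada {\cite[Propositions 5.3 and 2.7]{EK}}]\label{ek}
{\rm (1)} If $g$ is odd, then $w(f)$ depends only on the equivalence class of the Hurwitz
system in $\Hg$.

{\rm (2)} If two hyperelliptic fibrations are isomorphic and the Hurwitz system of one of
them generates $\Hg$, then their Hurwitz systems are equivalent in $\Hg$.
\end{thm}

\section{Counting relators with signs}

In this section we lift the relation \eqref{dirac} to an Artin braid group in such a way that
both relators occur with non-negative exponents.
We work with maps to symmetric products in place of the charts of \cite{EK}.

\subsection{Branch maps}

Let $d\geq 2$. We identify the space of unordered $d$--tuples in $\PP^1=\C\cup\{\infty\}$ with
the projective space $\PP^d$ of binary forms of degree $d$.
The tuples with a multiple point form a hypersurface $\DD$.
The tuples which avoid $\infty$ form the open set $\Sym^d\C\cong\C^d$, with coordinates
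\[
a=(a_1,\ldots ,a_d)=s(w),\qquad w=(w_1,\ldots ,w_d),
\]
where $s_i$ is the $i$th elementary symmetric function.
The discriminant $D$ is the polynomial with $D(s(w))=\prod_{i<j}(w_i-w_j)^2$.
The fundamental groups of $\PP^d-\DD$ and $\Sym^d\C-\DD$ are $B_d(S^2)$ and $B_d$.

For a continuous map $a\co\C\to\PP^d$, we call the points of $a^{-1}(\DD)$ \emph{critical}.
Near any other point, $a$ is given by $d$ continuous $\PP^1$--valued functions, its
\emph{sheets}.

\begin{defn}
A \emph{branch map} is a continuous map $a\co\C\to\PP^d$ with finitely many critical points,
such that the monodromy of a small counterclockwise loop around each of them is a half twist.
The monodromy of $a$ determines an equivalence class $[a]$ of systems of half twists in
$B_d(S^2)$. If $a$ takes values in $\Sym^d\C$, then $[a]$ is defined in $B_d$ as well.
We use the same terms for maps of a closed disk without critical points on the boundary.
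\end{defn}

The class $[a]$ is constant along a homotopy in which the critical points move continuously
and remain distinct. In particular it is not changed by a continuous family of M\"obius
transformations parametrized by $z\in\C$.

We shall construct maps by the following elementary fact.

\begin{lem}\label{model}
Let $Y$ be a connected manifold and $Z\subset\C$ a finite set.
Suppose that smooth maps to $Y$ are given on punctured neighborhoods of the points of
$Z\cup\{\infty\}$. Let $\pi_1(\C-Z)\to\pi_1(Y)$ be a homomorphism which has the same
local monodromies as these maps, up to conjugacy.
Then it is induced, up to conjugation, by a smooth map $\C-Z\to Y$ which agrees with
the given maps near the punctures.
\end{lem}

\begin{proof}
The homomorphism is induced by a continuous map, since $\C-Z$ is homotopy equivalent to a
graph. On an annulus around each puncture we insert a free homotopy to the given map,
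and then we smooth the result.
\end{proof}

\begin{defn}\label{standard}
Let $k$ and $e$ be non-negative integers, not both zero.
A smooth branch map $a\co\C\to\PP^d$ is \emph{standard of type $(d,k,e)$} if it satisfies
the following conditions:

(i) near each critical point, $a$ is holomorphic and transverse to $\DD$;

(ii) $a$ takes values in $\Sym^d\C$ except at $e$ points $p_1,\ldots ,p_e$, its \emph{poles},
and near $p_j$ the sheets are $1/(z-p_j)$ and $d-1$ distinct constants;

(iii) $a_i(z)=c_iz^{ik}$ for large $|z|$, where $c\in\C^d$ and $D(c)\neq 0$.
\end{defn}

The monodromy in $B_d$ around a pole is conjugate to $\rho_d^{-1}$, and that along a large
circle is $\Delta_d^k$. Hence a standard map gives a relation
\begin{equation}\label{count}
\gamma_1\cdots\gamma_n=\Delta_d^k\,\rho^{(1)}\cdots\rho^{(e)}\quad\text{in } B_d,
\end{equation}
where $(\gamma_1,\ldots ,\gamma_n)$ is a system of half twists which represents $[a]$
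and the $\rho^{(j)}$ are conjugates of $\rho_d$.
So $k$ and $e$ count the two relators. Comparison of exponent sums gives
\begin{equation}\label{number}
n=(d-1)(dk+2e).
\end{equation}

\subsection{Positivity of the counts}

We write $\db=\partial/\partial\bar z$. For a bounded function $v$ with compact support,
the Cauchy transform
\[
Tv(z):=\frac{1}{\pi}\int_{\C}\frac{v(\zeta)}{z-\zeta}\,dA(\zeta)
\]
is H\"older continuous, is $O(1/|z|)$ at infinity, and satisfies $\db Tv=v$ weakly.
These bounds depend only on $\sup|v|$ and on a disk containing the support.
The chain rule for composition with a holomorphic map holds for continuous functions with
locally bounded weak $\db$, as one sees by mollifying.
Thus, if $\db u=\theta u$ with $\theta$ bounded and compactly supported, then $ue^{-T\theta}$
is holomorphic. This is the \emph{similarity principle}.
It shows that a solution of $|\db u|\leq C|u|$ on a connected Riemann surface either
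vanishes identically or has only isolated zeros, all of positive index.

\begin{prop}\label{positive}
Let $(\alpha_1,\ldots ,\alpha_n)$ be a system of half twists in $B_N(S^2)$ which satisfies
\eqref{dirac}, with $n\geq 1$.
Then there is an integer $k\geq 0$ with $k\equiv\varepsilon\pmod 2$ such that one of the
following holds.

{\rm (A)} The system represents the class of a standard map of type $(N,k,e)$ for some
$e\geq 0$.

{\rm (B)} The system represents the image of the class of a standard map of type $(N-1,k,0)$
under the homomorphism $B_{N-1}\to B_N(S^2)$ which adds a strand at $\infty$.
\end{prop}

\begin{proof}
By Lemma \ref{model}, the system represents the class of a smooth branch map $a$ which
satisfies (i) of Definition \ref{standard}, and (iii) with $\varepsilon$ in place of $k$.
Let $\FF_\varepsilon\to\PP^1$ be the Hirzebruch surface which completes $\C\times\PP^1$ by the
coordinates $(1/z,w/z^{\varepsilon})$.
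The closure $C$ of $\{(z,w)\mid w\in a(z)\}$ is a closed embedded surface in $\FF_\varepsilon$.
The $\db$--derivatives of the sheets define a vertical vector field along $C$.
We extend it to a smooth vertical vector field $b(z,w)$ which vanishes for $z$ near $\infty$
and near the critical points.
Let $J$ be the almost complex structure whose $(1,0)$--forms are spanned by $dz$ and
$dw-b\,d\bar z$. The projection and its fibers are $J$--holomorphic, and the graph of $w(z)$
is $J$--holomorphic if and only if $\db w=b(z,w)$.

A K\"ahler form on $\FF_\varepsilon$ tames $J$ once a large multiple of the area form of the
base has been added to it. Let $\sigma$ be the class of the section $w=\infty$, so that
$\sigma^2=-\varepsilon$. For the integrable structure, exactly one stable curve of genus zero
in this class passes through $1-\varepsilon$ given points, and it is regular.
So the corresponding Gromov--Witten invariant is $1$, and $\sigma$ is represented by a
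connected union of $J$--holomorphic spheres
(see \cite{Gr} and McDuff and Salamon \cite[Chapters 5--7]{MS}).
Projecting to the base, we see that one of these spheres is a section $S$ and the others lie
in fibers. Thus $[S]=\sigma-jF$ with $j\geq 0$, where $F$ is the class of a fiber.
We put $k:=-[S]^2=\varepsilon+2j$.

The difference $u$ between $S$ and a sheet, taken in a local fiber coordinate, satisfies
$|\db u|\leq C'|u|$. Near $z=\infty$ and near the critical points, both $S$ and $C$ are
holomorphic. Hence either $S$ is a component of $C$, or $S\cap C$ consists of finitely many
points of positive index.

Consider the second case. Near $z=\infty$ and near each critical point we move $S$ by a small
generic M\"obius transformation, cut off over an annulus above which $S$ misses $C$.
After this, $S$ misses $C$ in the fibers over these points, and all indices are still positive.
A local perturbation then replaces an intersection of index $m$ by $m$ positive transverse
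intersections. Let $p_1,\ldots ,p_e\in\C$ be the projections of the intersection points.

We apply to $a$ a smooth family of M\"obius transformations, parametrized by $\C$, which sends
$S$ to $\infty$. The new map has the same class, and it takes values in $\Sym^N\C$ away from
the $p_j$. Its monodromy in $B_N$ around a critical point is a half twist.
At $p_j$ the reciprocal of one sheet has a zero of index one, so the monodromy there is
conjugate to $\rho_N^{-1}$. The complement of $S$ is a bundle of affine lines with Euler
number $k$, in which $C$ consists of $N$ disjoint sections near $z=\infty$.
So the monodromy along a large circle is $\Delta_N^k$.
By Lemma \ref{model} for $Y=\Sym^N\C-\DD$, a standard map of type $(N,k,e)$ has the same
monodromy. This is (A).

If $S$ is a component of $C$, the argument of the last paragraph applies to $C-S$, which has
$N-1$ sheets and misses $S$. This gives (B).
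\end{proof}

\subsection{Algebraic branch maps}

Let $k,e\geq 0$, and suppose that the number $n$ in \eqref{number} is positive.
We consider polynomials
\[
A(z,w)=\sum_{i=0}^dA_i(z)w^{d-i},\qquad \deg A_i\leq e+ik,
\]
with $A_0\neq 0$ if $e=0$.
The discriminant of $A$, as a binary form of degree $d$ in $w$, is a polynomial in $z$ of
degree at most $n$. Let $\mathcal{P}(d,k,e)$ be the set of those $A$ for which it has $n$
distinct zeros. Such an $A$ defines a holomorphic branch map.
It also defines a smooth curve in $\FF_k$ of class $d\sigma+(dk+e)F$, where $\sigma$ is the
class of the section $w=\infty$.
This curve has one simple tangency with each of $n$ fibers and is otherwise transverse to the
fibers.

The set $\mathcal{P}(d,k,e)$ is Zariski open in a vector space, hence connected.
When it is non-empty, its members therefore have a common class $\mathbf{h}(d,k,e)$.
For $e=0$ this class is defined in $B_d$.
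The next lemma trades two Dirac braid relators for $d$ relators $\rho_d$.
A combinatorial form of this exchange is used in the proof of \cite[Theorem 5.6]{EK}.

\begin{lem}\label{trade}
If $k\geq 2$ and $\mathcal{P}(d,k,e)$ is non-empty, then so is $\mathcal{P}(d,k-2,e+d)$, and
$\mathbf{h}(d,k,e)=\mathbf{h}(d,k-2,e+d)$ in $B_d(S^2)$.
\end{lem}

\begin{proof}
The transition matrices
$\left(\begin{smallmatrix} z^k&\tau z\\ 0&1\end{smallmatrix}\right)$ define a family of vector
bundles $\mathcal{E}_\tau$ on $\PP^1$, with $\mathcal{E}_0=\mathcal{O}\oplus\mathcal{O}(k)$ and
$\mathcal{E}_\tau\cong\mathcal{O}(1)\oplus\mathcal{O}(k-1)$ for $\tau\neq 0$.
A member of $\mathcal{P}(d,k,e)$ is a section of
$\Sym^d\mathcal{E}_0\otimes\mathcal{O}(e)=\bigoplus_i\mathcal{O}(e+ik)$.
This bundle has $H^1=0$, so the section extends to a family of sections of
$\Sym^d\mathcal{E}_\tau\otimes\mathcal{O}(e)$.
For small $\tau$ the discriminant still has $n$ distinct zeros in $\C$, and the class of the
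branch map is unchanged. For $\tau\neq 0$ the bundle is isomorphic to
$\Sym^d(\mathcal{O}\oplus\mathcal{O}(k-2))\otimes\mathcal{O}(e+d)$, which proves the lemma.
\end{proof}

\section{Deformation to algebraic maps}

In this section we prove that the class of a standard map is determined by its type.

\begin{prop}\label{deform}
Let $a^1$ be a standard map of type $(d,k,e)$. Then $\mathcal{P}(d,k,e)$ is non-empty and
$[a^1]=\mathbf{h}(d,k,e)$. If $e=0$, the equality holds in $B_d$.
\end{prop}

The proof is given in \S \ref{minimization}, after some lemmas.
When $e=0$, all maps to $\PP^d$ below take values in $\Sym^d\C$ and all classes are taken in
$B_d$.

\subsection{Classes of singular maps}

We first extend the definition of $[a]$ to certain maps which describe singular curves.

Let $a_0\in\DD$ be a tuple of which $\infty$ is not a multiple point.
A tuple near $a_0$ splits into clusters, one near each distinct point of $a_0$.
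For each cluster in $\C$ we record its mean $m$ and the elementary symmetric functions, of
degree at least two, of the differences $w_i-m$.
For a single point near $\infty$ we record its reciprocal and count it among the means.
These functions are holomorphic coordinates $(m,y)$ on $\PP^d$ near $a_0$, where $m$ collects
the means and $y$ the remaining functions. We call them \emph{cluster coordinates}.
In them $\DD$ has a reduced equation $D_0(y)=0$ which does not involve $m$, namely the product
of the discriminants of the clusters.

\begin{defn}
A continuous map $a\co\C\to\PP^d$ is \emph{tame} if it has finitely many critical points $z_l$,
if $\infty$ is not a multiple point of any $a(z_l)$, and if $y\circ a$ is holomorphic near
$z_l$ for the cluster coordinates at $a(z_l)$.

A \emph{frame} for $a$ consists of a closed disk $V$, disjoint closed disks
$V_l\subset\Int V$ centered at the $z_l$, and domains $U_l\supset a(V_l)$ of cluster
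coordinates at $a(z_l)$, such that $y\circ a$ is holomorphic on $\Int V_l$.
A continuous map $a'\co V\to\PP^d$ is \emph{adapted} to the frame if, for every $l$, we have
$a'(V_l)\subset U_l$ and $y\circ a'$ is holomorphic on $\Int V_l$.
It is \emph{generic} if in addition the zeros of $D_0(y\circ a')$ in $\Int V_l$ are simple.
\end{defn}

\begin{lem}\label{tame}
Let $a$ be a tame map with a frame.

{\rm (1)} Every adapted map is a uniform limit of generic maps.

{\rm (2)} All generic maps sufficiently close to $a|_V$ are branch maps of the same class.
This class does not depend on the frame, and we denote it by $[a]$.

{\rm (3)} Let $a'$ be a tame map whose critical points lie in $V$.
If $a'|_V$ is adapted and sufficiently close to $a|_V$, then $[a']=[a]$.
\end{lem}

\begin{proof}
(1) Add a small constant vector to $y\circ a'$ on $V_l$, and cut it off just outside $V_l$.
By Sard's theorem, for almost every vector the result misses the singular set of $\{D_0=0\}$
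over $\Int V_l$ and is transverse there to its regular part.

(2) A map close to $a|_V$ has all its critical points near the $z_l$.
If it is generic, a small loop around a critical point is sent to a positive meridian of $\DD$,
so it is a branch map. Let $a'$ and $a''$ be two such maps, written as $(m',y')$ and
$(m'',y'')$ over $V_l$. For complex $\tau$ with $|\tau|<2$, put $y_\tau:=y'+\tau(y''-y')$.
These maps are uniformly close to $y\circ a$, so the zeros of $D_0(y_\tau(z))$ stay near $z_l$.
They are the roots of a monic polynomial in $z$ with coefficients holomorphic in $\tau$.
Its discriminant is non-zero at $\tau=0$ and $\tau=1$, and hence along some path joining them.

Moving $\tau$ along this path and interpolating linearly between $m'$ and $m''$, we get a
homotopy from $a'$ to $a''$ over $V_l$. These homotopies extend to a homotopy over $V$ which
stays close to $a$: embed $\PP^d$ in a Euclidean space, extend the difference from $a$ by
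Tietze's theorem, and retract. Along this homotopy the critical points remain distinct, so
$[a']=[a'']$.
A generic map close enough to $a$ remains generic when the $V_l$ and $U_l$ are shrunk, and
enlarging $V$ adds no critical points of $a$. So the class is independent of the frame.

(3) Choose a frame for $a'$ with the same $V$, whose small disks and coordinate domains lie in
the $\Int V_l$ and the $U_l$. Translating a cluster does not change the differences inside its
subclusters. Hence, on small enough domains, the new coordinates $y$ are holomorphic functions
of the old coordinates $y$ alone.
It follows that a map which is generic for the frame of $a$, and close enough to $a'$, is
generic for the frame of $a'$. Such maps exist by (1), and by (2) their class is both $[a]$
and $[a']$.
\end{proof}

For a standard map the two definitions of $[a]$ agree, since the map is itself generic.

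\subsection{A uniform estimate}

We next prove an estimate for functions on coverings of the punctured plane.
On such a covering, $\db$ is taken with respect to the coordinate $z$ of the base.
The constants will not depend on the positions of the punctures.

\begin{lem}\label{estimate}
Let $d$ and $r$ be positive integers, $L_1>0$, and $\Omega\subset\C$ a compact set.
There are $C_1,\mu>0$ with the following property.
Let $\Sigma\to\C-Z$ be a $d$--sheeted covering, where $Z$ has at most $r$ points.
Let $\varphi\co\Sigma\to\C$ be a bounded continuous function which tends to $0$ as
$z\to\infty$, and put $M:=\sup|\varphi|$. Suppose that
\[
|\db\varphi|\leq (L_1|\varphi|+\eta)\,1_\Omega(z)+L_1M\,1_Y(z)
\]
for a number $\eta\geq 0$ and a measurable set $Y\subset\Omega$ of area at most $\mu$.
Then $M\leq C_1\eta$.
\end{lem}

\begin{proof}
If not, there is a sequence $(\Sigma_\nu,Z_\nu,\varphi_\nu,\eta_\nu,Y_\nu)$ with $M_\nu=1$,
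$\eta_\nu\to 0$, and $\area Y_\nu\to 0$.

For $1\leq i\leq d$, let $P_{i,\nu}(z)$ be the sum of the values of $\varphi_\nu^i$ over $z$.
Then $\db P_{i,\nu}$ is uniformly bounded and supported in $\Omega$.
The function $P_{i,\nu}-T\db P_{i,\nu}$ is bounded, is holomorphic off $Z_\nu$, and tends to
$0$ at infinity. Hence it is zero.
So the $P_{i,\nu}$ are equicontinuous and decay uniformly, and we may assume that they converge
uniformly on $\C$.
The maximum of $|\varphi_\nu|$ over $z$ is a continuous function of these power sums.
It therefore converges uniformly to a continuous function $m_\infty(z)$, which has supremum $1$
and tends to $0$ at infinity.

We may also assume that the sets $Z_\nu\cup\{\infty\}$ converge in $\PP^1$ to a finite set
$Z_\infty$. The surface $\PP^1-Z_\infty$ is exhausted by compact deformation retracts, each of
which misses $Z_\nu$ for large $\nu$, and it has only finitely many $d$--sheeted coverings.
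After passing to a subsequence, we can thus identify $\Sigma_\nu$ with a fixed covering
$\Sigma_\infty$ of $\PP^1-Z_\infty$ over larger and larger compact sets.
Since $\varphi_\nu$ and $\db\varphi_\nu$ are uniformly bounded, the $\varphi_\nu$ are locally
equicontinuous. A subsequence converges locally uniformly to a function $\varphi_\infty$ on
$\Sigma_\infty$ with
\[
|\db\varphi_\infty|\leq L_1|\varphi_\infty|\,1_\Omega .
\]
The maximum of $|\varphi_\infty|$ over $z$ is $m_\infty(z)$.

Choose a component of $\Sigma_\infty$ on which $\varphi_\infty$ is not identically zero.
There its zeros are isolated. So the product $u(z)$ of the values of $\varphi_\infty$ over $z$
on this component is not identically zero.
It is bounded, tends to $0$ at infinity, and satisfies $\db u=\theta u$ with
$|\theta|\leq dL_11_\Omega$.
Then $ue^{-T\theta}$ extends to a non-zero entire function which tends to $0$ at infinity.
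This is impossible.
\end{proof}

\subsection{A regularized equation}\label{equation}

We now fix a standard map $a^1$ of type $(d,k,e)$, with poles $p_j$ and with $c$ as in
Definition \ref{standard}. As in the proof of Proposition \ref{positive}, there is a smooth
function $b\co\C\times\C\to\C$ with compact support such that the sheets of $a^1$ satisfy
$\db w=b(z,w)$, and such that $b=0$ for $z$ near the poles and the critical points.
Choose $L>0$ which bounds $|b|$ and the Lipschitz constant of $b$ in $w$.
Let $\Omega$ be a large closed disk with small open disks around the poles removed, such that
$b=0$ for $z\notin\Omega$.

We would like to solve $\db w=tb(z,w)$ while $t$ decreases to $0$.
In the coordinates $a$ this equation need not be differentiable along $\DD$, so we modify it
there. For $w\in\C^d$, let $w^{ij}$ be the vector obtained by replacing both $w_i$ and $w_j$
with their mean. Norms on $\C^d$ are Euclidean.

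\begin{lem}\label{collapse}
For every $\epsilon>0$ there is a smooth $1$--Lipschitz map $\kappa\co\C^d\to\C^d$ which
commutes with permutations, such that $|\kappa_i(w)-w_i|\leq d\epsilon$ for all $i$, and
$\kappa(w)=\kappa(w^{ij})$ whenever $|w_i-w_j|<\epsilon$.
\end{lem}

\begin{proof}
Let $\kappa^0(w)$ be the point $x\in\C^d$ which minimizes the strictly convex function
$\frac12|x-w|^2+\epsilon\sum_{i<l}|x_i-x_l|$.
The map $\kappa^0$ commutes with permutations, and it is $1$--Lipschitz, as is every proximal
map (Moreau \cite{Mor}). The minimizer is characterized by the equations
\[
w_i-x_i=\epsilon\sum_{l\neq i}u_{il}
\]
for some numbers $u_{il}=-u_{li}$ with $|u_{il}|\leq 1$, where
$u_{il}=(x_i-x_l)/|x_i-x_l|$ if $x_i\neq x_l$. In particular $|x_i-w_i|\leq d\epsilon$.

Suppose that $|w_i-w_j|\leq 2\epsilon$, and let $x=\kappa^0(w^{ij})$.
By symmetry $x_i=x_j$. Averaging the numbers $u$ over the transposition of $i$ and $j$, we may
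assume that $u_{ij}=0$. If we now replace $u_{ij}=-u_{ji}$ by $(w_i-w_j)/(2\epsilon)$, the
equations show that $x=\kappa^0(w)$. Thus $\kappa^0(w)=\kappa^0(w^{ij})$.
The convolution of $\kappa^0$ with a radial mollifier supported in the ball of radius
$\epsilon/2$ has all the required properties.
\end{proof}

\begin{lem}\label{field}
For any $\delta,R>0$ there are smooth maps $\beta,B\co\C\times\C^d\to\C^d$ with
$B(z,s(w))=ds_w\,\beta(z,w)$ which satisfy the following conditions:

{\rm (i)} $\beta(z,\cdot)=0$ if $b(z,\cdot)=0$, and $\beta_i(z,w)=b(z,w_i)$ if
$|D(s(w))|\geq\delta$;

{\rm (ii)} $|\beta_i|\leq L$ and $|\beta_i-\beta_j|\leq L|w_i-w_j|$;

{\rm (iii)} the real derivative $d_w\beta$ has norm at most $2L$ for $|w|\leq R$;

{\rm (iv)} every point of $\DD\cap\Sym^d\C$ has a neighborhood on which, for all $z$, the
vector field $B(z,\cdot)$ has zero $y$--component in cluster coordinates.
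\end{lem}

\begin{proof}
Let $\chi$ be a smooth function of $D(s(w))$ with values in $[0,1]$, equal to $1$ for
$|D|\leq\delta/2$ and to $0$ for $|D|\geq\delta$. With $\kappa$ as in Lemma \ref{collapse}, put
\[
\beta_i(z,w):=(1-\chi)\,b(z,w_i)+\chi\,b(z,\kappa_i(w)).
\]
Then (i) is clear. The Lipschitz bound for $\kappa$, applied to $w$ and its image under a
transposition, gives $|\kappa_i-\kappa_j|\leq|w_i-w_j|$, and (ii) follows.
The norm of $d_w\beta$ is at most $L+L|d\chi|\,|\kappa(w)-w|$, which gives (iii) when
$\epsilon$ is small.

Since $\beta$ commutes with permutations, $B$ is well defined, and it is smooth off $\DD$.
Let $w^0$ be a vector with $s(w^0)\in\DD$. Near $w^0$ we have $\chi=1$.
If $w^0_i=w^0_j$, then $\kappa(w)=\kappa(w^{ij})$ near $w^0$, and hence also
$\kappa_i=\kappa_j$ there. So near $w^0$ the map $\kappa$ is a smooth function of the means of
the clusters, and its components are equal within each cluster.
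Thus $\beta$ translates each cluster with a velocity which depends smoothly on $(z,m)$.
This shows that $B$ is smooth in cluster coordinates and proves (iv).
\end{proof}

Let $\mathcal{A}$ be the set of $d$--tuples $h$ of rational functions such that the poles of
$h_i$ in $\C$ are simple and lie among the $p_j$, the residue of $h_1$ at every $p_j$ is $1$,
and $h_i/z^{ik}\to c_i$ as $z\to\infty$.
It is an affine space. Its space of directions $\mathcal{A}_0$ is spanned over $\C$ by
\begin{equation}\label{directions}
z^l\,\mathbf{e}_i\quad (0\leq l<ik,\ 1\leq i\leq d),\qquad
(z-p_j)^{-1}\,\mathbf{e}_i\quad (1\leq j\leq e,\ 2\leq i\leq d),
\end{equation}
where $\mathbf{e}_1,\ldots ,\mathbf{e}_d$ is the standard basis of $\C^d$.

We write $L^p$ for $L^p(\Omega,\C^d)$ and extend its elements by zero.
The operator $T$ is compact from $L^4$ to $C^0(\Omega,\C^d)$.
For $B$ as in Lemma \ref{field}, the map
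\[
G\co\mathbb{R}\times\mathcal{A}\times L^4\to L^4,\qquad G(t,h,v):=v-tB(\,\cdot\,,h+Tv)
\]
is therefore of class $C^1$, and its derivative in $v$ is the identity plus a compact operator.

\begin{defn}
A \emph{solution} is a zero $(t,h,v)$ of $G$ with $0\leq t\leq 2$.
We associate with it the map $a:=h+Tv$, which satisfies $\db a=tB(z,a)$ away from the $p_j$.
\end{defn}

Because $k\geq 0$, we have $a_i/z^{ik}\to c_i$ at infinity. Put $q(z):=\prod_j(z-p_j)$.
The coefficients of
\begin{equation}\label{form}
q(z)\bigl(w^d-a_1(z)w^{d-1}+\cdots+(-1)^da_d(z)\bigr)
\end{equation}
are holomorphic near $p_j$, and at $z=p_j$ this polynomial has degree exactly $d-1$ in $w$.
So $a$ extends to a continuous map $\C\to\PP^d$, holomorphic outside $\Omega$.
Near $p_j$, one point of $a(z)$ is $O(1/|z-p_j|)$ and the other $d-1$ points are bounded.

We measure the size of a solution by
\[
E(a):=\int_\Omega H(a(z))\,dA,\qquad
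H(a):=\Bigl(1+\sum_{i=1}^d|a_i|^{2\ell/i}\Bigr)^{1/(2\ell)},\qquad \ell:=d!\,.
\]
The function $H$ is smooth. At $a=s(w)$, the sum is a real homogeneous polynomial of degree
$2\ell$ in $w$ which is positive for $w\neq 0$. Hence there is a constant $\Lambda>0$ with
\begin{equation}\label{weight}
H(s(w))\geq|w|/\Lambda,\qquad |d(H\circ s)|\leq\Lambda .
\end{equation}

\begin{lem}\label{solutions}
Let $n$ be given by \eqref{number}.

{\rm (1)} A solution has at most $n$ critical points.
The area of $\{z\in\Omega\mid |D(a(z))|\leq\delta\}$ is at most $C_2\delta^{2/n}$, where $C_2$
is independent of the solution and of the choices in Lemma \ref{field}.

{\rm (2)} For every $K>0$ there is a number $R(K)$, independent of the choices in Lemma
\ref{field}, with the following property.
If a solution has $E(a)\leq 2K$, and $a(z)=s(w)$ with $z\in\Omega$, then $|w|\leq R(K)$.

{\rm (3)} For fixed $B$, the solutions with $E(a)\leq 2K$ form a compact set.

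{\rm (4)} For fixed $B$, the map $a$ of every solution is tame, and $[a]$ is locally constant
on the set of solutions.
\end{lem}

\begin{proof}
(1) Off $\DD$ we have $dD(B)=2D\sum_{i<j}(\beta_i-\beta_j)/(w_i-w_j)$.
So $|dD(B)|\leq d(d-1)L|D|$ there, and by continuity everywhere.
The discriminant of the binary form \eqref{form} is $\tilde D:=q^{2d-2}D(a)$.
It is continuous on $\C$, its zeros are the critical points, and
$\db\tilde D=\theta\tilde D$ with $|\theta|\leq 2d(d-1)L\,1_\Omega$.
Moreover $\tilde D/z^n\to D(c)$ at infinity. The similarity principle gives
\[
\tilde D(z)=D(c)\,e^{T\theta(z)}\prod_{l=1}^n(z-z_l)
\]
for some $z_1,\ldots ,z_n\in\C$.
Thus $|D(a(z))|\geq c_0\prod_l|z-z_l|$ on $\Omega$, with a uniform constant $c_0>0$.
The set in question is covered by $n$ disks of radius $(\delta/c_0)^{1/n}$.

(2) Let $W$ be the maximum of $|w|$ over $\Omega$. Since $|\beta_j|\leq L$, the components
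$v_i$ and $Tv_i$ are bounded by a uniform multiple of $W^{i-1}$.
Suppose that $W\to\infty$ along a sequence of solutions, for which $B$ may vary.
The tuples $w/W$ have the coordinates $a_i/W^i=h_i/W^i+O(1/W)$.
So the functions $h_i/W^i$ are bounded on $\Omega$, and they lie in a fixed
finite-dimensional space. Along a subsequence, the tuples $w/W$ converge uniformly on $\Omega$
to a continuous family of tuples whose maximal norm is $1$.
Hence $W^{-1}\int_\Omega|w|\,dA$ has a positive limit, and $E(a)\to\infty$ by \eqref{weight}.

(3) By (2), $a$ and $v$ are uniformly bounded on $\Omega$, and so is $h$.
In any sequence of such solutions we may therefore assume that $t$, $h$, and $Tv|_\Omega$
converge, the last uniformly. Then $v=tB(\,\cdot\,,h+Tv)$ converges as well.

(4) We have seen that $\infty$ is never a multiple point of $a(z)$.
Let $z_l$ be a critical point. If $z_l\notin\Omega$, choose $V_l$ disjoint from $\Omega$, so
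that every solution is holomorphic on $V_l$.
If $z_l\in\Omega$, choose $U_l$ as in Lemma \ref{field} (iv). Then
$\db(y\circ a')=0$ on $\Int V_l$ for every solution $a'$ with $a'(V_l)\subset U_l$.
Thus $a$ is tame, and all nearby solutions are adapted to one frame of $a$.
Convergence of solutions implies locally uniform convergence of the maps to $\PP^d$.
Also, the limits $a_i/z^{ik}\to c_i$ are uniform for bounded $(h,v)$, so the critical points
of nearby solutions lie in a fixed disk $V$. Now Lemma \ref{tame} (3) applies.
\end{proof}

\subsection{Minimization}\label{minimization}

We are ready to carry out the deformation.

\begin{proof}[Proof of Proposition \ref{deform}]
We choose the constants in the following order.
Let $C_1$ and $\mu$ be given by Lemma \ref{estimate} for $d$, $r=n+e$, $L_1=4dL$, and $\Omega$.
Take
\begin{equation}\label{penalty}
K>\max\{E(a^1),\ dL\,C_1\Lambda\area\Omega\},
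\end{equation}
and put $R:=R(K)$. Take $\delta>0$ so small that $C_2\delta^{2/n}\leq\mu$, and that
$|D(a^1(z))|>\delta$ whenever $b(z,\cdot)\neq 0$.
Finally fix $\beta$ and $B$ as in Lemma \ref{field} for these $\delta$ and $R$.

By Lemma \ref{field} (i) we have $\db a^1=B(z,a^1)$, and $a^1-T\db a^1$ belongs to
$\mathcal{A}$. So $a^1$ comes from a solution with $t=1$. Put
\[
\Psi(t,h,v):=E(h+Tv)+Kt .
\]
Its value at this solution is less than $2K$.
By Lemma \ref{solutions} (3) and (4), $\Psi$ attains a minimum on the set of solutions with
$[a]=[a^1]$. Let $(t,h,v)$ be a minimizer and $a=h+Tv$. Then $t<2$ and $E(a)<2K$.
We claim that $t=0$. Suppose that $t>0$.

\emph{Step 1: a multiplier.}
All zeros of $G$ near $(t,h,v)$ are solutions of the same class, so $(t,h,v)$ is a local
minimum of $\Psi$ on $G^{-1}(0)$. The derivative of $(\Psi,G)$ at this point is a Fredholm
operator. It is not surjective, since otherwise the implicit function theorem would give nearby
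zeros of $G$ with smaller $\Psi$.
Write $\psi\cdot\xi=\sum_i\psi_i\xi_i$ and
$\langle\psi,v\rangle=\re\int_\Omega\psi\cdot v\,dA$.
There is then a non-zero pair $(\lambda,\psi)\in\mathbb{R}\times L^{4/3}$ with
$\lambda\,d\Psi=\langle\psi,dG\rangle$.

Let $B'$ be the real derivative of $B(z,\cdot)$ at $a(z)$, and define $u\in L^{4/3}$ by
\begin{equation}\label{defu}
\re(u\cdot\xi)=\lambda\,dH_{a(z)}(\xi)+t\re(\psi\cdot B'\xi)\qquad(\xi\in\C^d).
\end{equation}
Varying $t$, $h$, and $v$ separately, and using
$\langle u,T\dot v\rangle=-\langle Tu,\dot v\rangle$, we obtain
\begin{equation}\label{lagrange}
\lambda K=-\langle\psi,B(\,\cdot\,,a)\rangle,\qquad
\langle u,\mathcal{A}_0\rangle=0,\qquad \psi=-Tu\ \text{ on }\Omega .
\end{equation}
By Young's inequality, $T$ maps $L^{4/3}$ to $L^3$ and $L^3$ to $L^\infty$.
Hence \eqref{defu} and \eqref{lagrange} show that $\psi$ and $u$ are bounded.
We extend $\psi$ to $\C$ as $-Tu$. It is continuous, and holomorphic outside $\Omega$.
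Since $\mathcal{A}_0$ is the complex span of \eqref{directions}, the second equation of
\eqref{lagrange} says that
\begin{equation}\label{vanishing}
\psi_i(z)=O(|z|^{-ik-1})\ \text{ at infinity},\qquad \psi_i(p_j)=0\ \text{ for } i\geq 2 .
\end{equation}

\emph{Step 2: the multiplier on the sheets.}
Let $Z$ consist of the critical points of $a$ and the $p_j$. It has at most $n+e$ points.
The sheets $w_1,\ldots ,w_d$ of $a$ form a $d$--sheeted covering $\Sigma\to\C-Z$, and they
satisfy $\db w=t\beta(z,w)$. Put
\[
\varphi_j:=\sum_{i=1}^d\psi_i\,\frac{\partial s_i}{\partial w_j}(w),
\qquad\text{so that}\qquad \varphi\cdot\xi=\psi\cdot ds_w\,\xi .
\]
Here $\partial s_i/\partial w_j$ is the $(i-1)$st elementary symmetric function of the sheets
other than $w_j$. So the $\varphi_j$ are the values of a single function on $\Sigma$.
This symmetric function is $1$ for $i=1$. In general it has at most the growth of a simple pole
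at each pole of $a$, and it is $O(|z|^{(i-1)k})$ at infinity.
By \eqref{vanishing}, the function on $\Sigma$ is bounded, and it is $O(|z|^{-k-1})$ at
infinity. As $k\geq 0$, it tends to $0$ there. Let $M$ be the supremum of its modulus.

Differentiating $B(z,s(w))=ds_w\,\beta(z,w)$ in a constant direction $\xi\in\C^d$ gives
\[
B'ds_w\,\xi=d^2s_w(\xi,\beta)+ds_w\,(d_w\beta)\xi .
\]
Since $s$ is holomorphic and $\db\psi=-u$, we also have
\[
\db\varphi\cdot\xi=-u\cdot ds_w\,\xi+t\,\psi\cdot d^2s_w(\beta,\xi).
\]
We take real parts and substitute \eqref{defu}. The terms with $d^2s$ cancel, and over
$\Omega$ we get
\[
\re(\db\varphi\cdot\xi)=-\lambda\,d(H\circ s)_w(\xi)-t\re\bigl(\varphi\cdot(d_w\beta)\xi\bigr).
\]
Outside $\Omega$ we have $\db\varphi=0$.

\emph{Step 3: the contradiction.}
Let $Y:=\{z\in\Omega\mid |D(a(z))|\leq\delta\}$, which has area at most $\mu$.
In the last equation let $\xi$ run through the multiples of $\mathbf{e}_j$ of norm one.
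Over $\Omega-Y$ the derivative $d_w\beta$ is diagonal by Lemma \ref{field} (i), so that
\[
|\db\varphi_j|\leq\Lambda|\lambda|+2L|\varphi_j| .
\]
Over $Y$ we use $|w|\leq R$ and Lemma \ref{field} (iii), which give
$|\db\varphi_j|\leq\Lambda|\lambda|+4dLM$.
Lemma \ref{estimate} now shows that $M\leq C_1\Lambda|\lambda|$.
Since $\psi\cdot B=\varphi\cdot\beta$, the first equation of \eqref{lagrange} yields
\[
|\lambda|K\leq dLM\area\Omega\leq|\lambda|\,dL\,C_1\Lambda\area\Omega .
\]
By \eqref{penalty} we have $\lambda=0$. Then $M=0$, and $\psi=0$ because $ds_w$ is invertible
over $\C-Z$. This contradicts the choice of $(\lambda,\psi)$, and the claim is proved.

\emph{Step 4: the algebraic map.}
As $t=0$, we have $v=0$ and $a=h$. So \eqref{form} is a polynomial $A(z,w)$ with
$\deg A_i\leq e+ik$, whose discriminant has degree exactly $n$.
Add small constants to the $A_i$. The discriminant keeps its degree, and its zeros move little.
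By Sard's theorem they become simple for almost every choice of constants.
The perturbed polynomial lies in $\mathcal{P}(d,k,e)$, and it defines a generic map close to
$a$ for a frame of $a$. By Lemma \ref{tame} (2), $\mathbf{h}(d,k,e)=[a]=[a^1]$.
\end{proof}

\section{Holomorphicity and classification}

In this section we prove the conjecture of Siebert and Tian and list all irreducible
hyperelliptic Lefschetz fibrations over $S^2$.

\begin{thm}\label{main}
Every irreducible hyperelliptic Lefschetz fibration of genus $g\geq 2$ over $S^2$ is
holomorphic. More precisely, it is isomorphic to the fibration induced by the ruling on a
double covering of a Hirzebruch surface branched along a smooth algebraic curve.
\end{thm}

\begin{proof}
Let $(t_1,\ldots ,t_n)$ be the Hurwitz system, and choose $(\alpha_1,\ldots ,\alpha_n)$ and
$\varepsilon$ as in \eqref{dirac}. Proposition \ref{positive} gives a standard map, of type
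$(N,k,e)$ in case (A) and of type $(N-1,k,0)$ in case (B).
Consider its relation \eqref{count}. By Lemma \ref{lift}, the image of
$(\gamma_1,\ldots ,\gamma_n)$ in $\Hg$ is equivalent to $(t_1,\ldots ,t_n)$, so its product
is $1$. By \eqref{images} this product is $\iota^e$ in case (A) and $\iota^k$ in case (B).
Hence
\begin{equation}\label{parity}
e\ \text{is even in case (A)},\qquad k\ \text{is even in case (B)}.
\end{equation}

By Proposition \ref{deform}, the standard map has the same class as an algebraic branch map
of the same type. In case (A), let $C\subset\FF_k$ be the corresponding curve.
In case (B) the corresponding curve misses the section $w=\infty$, and we let $C$ be the union
of the two. In both cases $C$ is smooth, and its class is
\[
N\sigma+(Nk+e)F\qquad\text{or}\qquad N\sigma+(N-1)kF,
\]
respectively. By \eqref{parity} this class is divisible by two, so there is a double covering
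$X\to\FF_k$ branched along $C$, with $X$ a smooth projective surface.

The curve $C$ has one simple tangency with each of $n$ fibers and is otherwise transverse to
the fibers. Therefore $X\to\PP^1$ is a holomorphic Lefschetz fibration of genus $g$.
Its Hurwitz system consists of the Dehn twists in $\Hg$ which cover the half twists of $C$.
By Lemma \ref{lift}, this system is equivalent to $(t_1,\ldots ,t_n)$.
\end{proof}

We now turn to the classification. Following \cite{EK}, we put
\begin{gather*}
I:=(\zeta_1,\ldots ,\zeta_{2g+1},\zeta_{2g+1},\ldots ,\zeta_1),\\
C_{\rm I}:=(\zeta_1,\ldots ,\zeta_{2g+1})^{2g+2},\qquad
C_{\rm II}:=(\zeta_1,\ldots ,\zeta_{2g})^{4g+2},
\end{gather*}
where products and powers denote concatenation.
The systems $I^2$, $C_{\rm I}$, and $C_{\rm II}$ have product $1$, and their concatenations
describe fiber sums.

\begin{thm}\label{classification}
Every irreducible hyperelliptic Lefschetz fibration of genus $g\geq 2$ over $S^2$ is
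isomorphic to the fibration given by exactly one of the Hurwitz systems
\[
I^{2m}\ \ (m\geq 1),\qquad C_{\rm I}\,I^{2m}\ \ (m\geq 0),\qquad C_{\rm II}^m\ \ (m\geq 1).
\]
Two such fibrations are isomorphic if and only if
{\rm (i)} they have the same number of singular fibers;
{\rm (ii)} both are transitive or neither is;
and {\rm (iii)} they have the same invariant $w$, when $g$ is odd.
\end{thm}

\begin{proof}
We keep the notation of the previous proof.

In case (A), write $k=\varepsilon+2j$, and write $e+Nj=2m$ by \eqref{parity}.
By Proposition \ref{deform} and Lemma \ref{trade}, the class of $(\alpha_1,\ldots ,\alpha_n)$
is $\mathbf{h}(N,\varepsilon,2m)$, and $n=(N-1)(N\varepsilon+4m)$.
So in case (A) the class is determined by $n$ and $\varepsilon$.
Now replace every $\zeta_i$ by $x_i$ in the system $C_{\rm I}^\varepsilon I^{2m}$.
The result has length $n$ and product $\Delta_N^\varepsilon$ in $B_N(S^2)$.
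It is transitive on the strands, so it cannot satisfy (B).
It therefore satisfies (A) and has the same class as $(\alpha_1,\ldots ,\alpha_n)$.
By Lemma \ref{lift}, $(t_1,\ldots ,t_n)$ is equivalent to $C_{\rm I}^\varepsilon I^{2m}$ in
$\Hg$.

In case (B), write $k=2m$. The same replacement turns $C_{\rm II}^m$ into a system in $B_{N-1}$
with product $\Delta_{N-1}^k$. By Lemma \ref{model} it comes from a standard map of type
$(N-1,k,0)$. By Proposition \ref{deform} and Lemma \ref{lift}, $(t_1,\ldots ,t_n)$ is
equivalent to $C_{\rm II}^m$ in $\Hg$.

The data in (i), (ii), and (iii) are invariants of equivalence in $\Hg$, by Theorem \ref{ek}
(1), and they separate the listed systems. Indeed, only the third family is intransitive, and
within each family $n$ determines $m$. For $C_{\rm I}^\varepsilon I^{2m}$ we have
\[
n=2(2g+1)\bigl((g+1)\varepsilon+2m\bigr).
\]
So $n$ determines $\varepsilon$ when $g$ is even, while $w=\varepsilon$ when $g$ is odd.

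It remains to see that different systems in the list give non-isomorphic fibrations.
If one of them belongs to the first two families, it generates $\Hg$ and Theorem \ref{ek} (2)
applies. Two systems of the third family have different lengths.
\end{proof}

\section{Examples and remarks}

In this section we illustrate the classification and comment on its hypotheses.

We begin with genus two, where every Lefschetz fibration is hyperelliptic.

\begin{exmp}
For $g=2$ the systems $I^2$, $C_{\rm I}$, and $C_{\rm II}$ have lengths $20$, $30$, and $40$.
By Theorem \ref{classification}, every irreducible Lefschetz fibration of genus two over $S^2$
is a fiber sum of copies of the three corresponding fibrations.
For holomorphic fibrations this goes back to Chakiris \cite{Ch} (see also \cite{Sm}), and for
transitive fibrations to Siebert and Tian \cite{ST2}. Neither assumption is needed here.
\end{exmp}

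We next determine some twisted fiber sums.

\begin{exmp}
Let $\phi\in\Hg$, and concatenate $C_{\rm II}$ with its conjugate by $\phi$.
This system has length $8g(2g+1)$, and it satisfies \eqref{dirac} with $\varepsilon=0$.
The entries of $C_{\rm II}$ all fix one of the $2g+2$ fixed points of the involution, and they
generate a group which is transitive on the others.
If $\phi$ fixes that point, the system is intransitive, and so it is equivalent to
$C_{\rm II}^2$. For every other $\phi$ it is transitive, and so it is equivalent to $I^{4g}$.
\end{exmp}

Two remarks conclude the paper.

\begin{rem}
Each system in Theorem \ref{classification} contains $\zeta_1,\ldots ,\zeta_{2g}$.
Hence the total space of an irreducible hyperelliptic Lefschetz fibration over $S^2$ is simply
connected. Its monodromy group is either $\Hg$ or a conjugate of
$\langle\zeta_1,\ldots ,\zeta_{2g}\rangle$.
\end{rem}

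\begin{rem}
Irreducibility cannot be dropped from Theorem \ref{main}, by the examples in \cite{OS} and
\cite{Sm}. A separating vanishing cycle corresponds to a singular point of the branch curve.
Our deformation preserves the class of a smoothing of the curve, but it need not preserve its
singular points. We also make no claim for bases of positive genus.
The genus of the base enters twice: in finding a section of non-positive square, which gives
$k\geq 0$, and in the use of Liouville's theorem in Lemma \ref{estimate}.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Au} D.~Auroux, \emph{Fiber sums of genus 2 Lefschetz fibrations},
Turkish J. Math. \textbf{27} (2003), 1--10.

\bibitem{AS} D.~Auroux and I.~Smith, \emph{Lefschetz pencils, branched covers and symplectic
invariants}, in: Symplectic 4-manifolds and algebraic surfaces, Lecture Notes in Math. 1938,
Springer, 2008, 1--53.

\bibitem{BH} J.~S.~Birman and H.~M.~Hilden, \emph{On the mapping class groups of closed
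surfaces as covering spaces}, in: Advances in the theory of Riemann surfaces,
Ann. of Math. Studies 66, Princeton Univ. Press, 1971, 81--115.

\bibitem{Ch} K.~Chakiris, \emph{The monodromy of genus two pencils},
Ph.D. thesis, Columbia University, 1983.

\bibitem{Do} S.~K.~Donaldson, \emph{Lefschetz pencils on symplectic manifolds},
J. Differential Geom. \textbf{53} (1999), 205--236.

\bibitem{EK} H.~Endo and S.~Kamada, \emph{Counting Dirac braid relators and hyperelliptic
Lefschetz fibrations}, arXiv:1508.07687.

\bibitem{GS} R.~E.~Gompf and A.~I.~Stipsicz, \emph{4-manifolds and Kirby calculus},
Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem{Gr} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds},
Invent. Math. \textbf{82} (1985), 307--347.

\bibitem{HJBV} T.~D.~Hocking, A.~Joulin, F.~Bach, and J.-P.~Vert,
\emph{Clusterpath: an algorithm for clustering using convex fusion penalties},
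Proceedings of the 28th International Conference on Machine Learning, 2011.

\bibitem{HLS} H.~Hofer, V.~Lizan, and J.-C.~Sikorav, \emph{On genericity for holomorphic curves
in four-dimensional almost-complex manifolds}, J. Geom. Anal. \textbf{7} (1997), 149--159.

\bibitem{Ka} A.~Kas, \emph{On the handlebody decomposition associated to a Lefschetz
fibration}, Pacific J. Math. \textbf{89} (1980), 89--104.

\bibitem{KK} V.~M.~Kharlamov and Vik.~S.~Kulikov, \emph{On braid monodromy factorizations},
Izv. Math. \textbf{67} (2003), 499--534.

\bibitem{Ma} Y.~Matsumoto, \emph{Lefschetz fibrations of genus two: a topological approach},
in: Topology and Teichm\"uller spaces (Katinkulta, 1995), World Scientific, 1996, 123--148.

\bibitem{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology},
second edition, Amer. Math. Soc. Colloq. Publ. 52, 2012.

\bibitem{Mo} B.~Moishezon, \emph{Complex surfaces and connected sums of complex projective
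planes}, Lecture Notes in Math. 603, Springer, 1977.

\bibitem{Mor} J.-J.~Moreau, \emph{Proximit\'e et dualit\'e dans un espace hilbertien},
Bull. Soc. Math. France \textbf{93} (1965), 273--299.

\bibitem{OS} B.~Ozbagci and A.~I.~Stipsicz, \emph{Noncomplex smooth 4-manifolds with genus-2
Lefschetz fibrations}, Proc. Amer. Math. Soc. \textbf{128} (2000), 3125--3128.

\bibitem{Sh} V.~V.~Shevchishin, \emph{Pseudoholomorphic curves and the symplectic isotopy
problem}, arXiv:math/0010262.

\bibitem{ST1} B.~Siebert and G.~Tian, \emph{On hyperelliptic $C^\infty$-Lefschetz fibrations of
four-manifolds}, Commun. Contemp. Math. \textbf{1} (1999), 255--280.

\bibitem{ST2} B.~Siebert and G.~Tian, \emph{On the holomorphicity of genus two Lefschetz
fibrations}, Ann. of Math. (2) \textbf{161} (2005), 959--1020.

\bibitem{Sm} I.~Smith, \emph{Lefschetz fibrations and the Hodge bundle},
Geom. Topol. \textbf{3} (1999), 211--233.

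\end{thebibliography}

\end{document}
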